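\documentclass[onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}

\begin{document}

\title{On the best constant in Bourgain's $\Lambda(p)$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bourgain solved Rudin's $\Lambda(p)$ problem by finding, for every $p>2$, about $N^{2/p}$ frequencies in $[1,N]$ on whose span the $L^p$ and $L^2$ norms are equivalent. Asymptotically, the constant of equivalence cannot be smaller than the Gaussian value $\gamma_p=\Gamma(1+p/2)^{1/p}$. This value was known to be attainable when $p$ is an even integer. We prove that it can be approached for every real $p$ above an absolute constant, and for no $p$ in $(2,4)$. For large $p$ we also determine the constant of a random set at every density. If $N$ is prime and the set has about $s$ elements in $\Z/N\Z$, with $s\to\infty$, then the $p$-th power of its constant is asymptotic to $\gamma_p^p+s^{p/2}/N$.
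\end{abstract}

\section{Introduction}

Sets of frequencies on which different $L^p$ norms are comparable are a classical subject of harmonic analysis, with uses in restriction theory and Banach space geometry. For $A\subset\Z$ and $p>2$, put
\[K_p(A):=\sup \|F\|_p/\|F\|_2,\]
where $F$ runs over the nonzero trigonometric polynomials on $\mathbb R/\Z$ with frequencies in $A$. If $K_p(A)$ is finite, $A$ is called a \emph{$\Lambda(p)$ set}. Rudin \cite{rud} asked whether there are $\Lambda(p)$ sets which are not $\Lambda(q)$ for any $q>p$, and he constructed them for even integers $p\ge4$. Bourgain \cite{bou} answered the question for all $p>2$ by means of the following result.

\emph{For every $p>2$ there is a constant $C(p)$ such that, for every $N$, some set $A\subset\{1,\dots,N\}$ with $|A|\ge N^{2/p}$ satisfies $K_p(A)\le C(p)$.}

The exponent $2/p$ is optimal. We are concerned with the constant. Let $G$ be a standard complex Gaussian variable, so that $\E|G|^2=1$, and let
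\[\gamma_p:=\|G\|_p=\Gamma(1+p/2)^{1/p}.\]
Every large set contains many nearly independent frequencies. Hence $K_p(A)\ge\gamma_p-o(1)$ as $|A|\to\infty$ (see Section \ref{sec-int}). When $p=2h$ is even, this bound is matched by sets of about $N^{1/h}$ integers with distinct $h$-fold sums \cite{rud,bc}, as one sees by expanding $|F|^{2h}$. For other $p$ there is no such expansion, and to our knowledge the best constant has not been determined for any of them. We prove

\begin{thm}\label{thm-int}
There is an absolute constant $p_0$ such that the following statements hold for every real $p\ge p_0$ and every $\varepsilon>0$.
\begin{itemize}
\item[(i)] There is $c>0$ such that, for every $N$, some $A\subset\{1,\dots,N\}$ has $|A|\ge cN^{2/p}$ and $K_p(A)\le\gamma_p+\varepsilon$.
\item[(ii)] There is a set $A\subset\Z$ with $K_p(A)\le\gamma_p+\varepsilon$ which is not $\Lambda(q)$ for any $q>p$.
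\end{itemize}
If $2<p<4$, both statements are false for small $\varepsilon$.
\end{thm}

Theorem \ref{thm-int} comes from an asymptotic formula for random sets. Let $N$ be prime, let $\Z_N=\Z/N\Z$ carry the uniform probability, and write $e_n(x)=\exp(2\pi inx/N)$. For $\Lambda\subset\Z_N$, define $K_p(\Lambda)$ as above, using the span of the $e_n$, $n\in\Lambda$.

\begin{thm}\label{thm-ran}
Let $p>4$. Let $\Lambda$ contain each element of $\Z_N$ independently with probability $s/N$, where $s=s(N)\to\infty$. Then, with probability tending to one,
\begin{equation}\label{eq-two}
(1-o(1))\Big(\gamma_p^p+\frac{s^{p/2}}N\Big)\le K_p(\Lambda)^p\le(1+o(1))\Big(8\gamma_p^p+\frac{s^{p/2}}N\Big).
\end{equation}
If $p\ge p_0$, or if $p\ge5$ and $s\le N^{2/p_0}$, then with probability tending to one
\begin{equation}\label{eq-main}
K_p(\Lambda)^p=(1+o(1))\Big(\gamma_p^p+\frac{s^{p/2}}N\Big).
\end{equation}
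\end{thm}

\subsection{Discussion of the Main Theorems}

Talagrand \cite{tal} gave a second proof of Bourgain's theorem and extended it to smooth Banach spaces. Later extensions include Orlicz spaces \cite{ryou} and the majorant problem for random sets \cite{ms}. These estimates hold up to unspecified constants, and in \cite{ms} generally up to $N^\varepsilon$. Formula (\ref{eq-main}) identifies the constant below, at and above the critical size $N^{2/p}$. Both of its terms are realized by the polynomial with equal coefficients, the first by its typical values and the second by its value at $0$. Thus no choice of coefficients does asymptotically better.

Some restriction on $p$ is needed in (\ref{eq-main}). For $s=N^{0.3}$, a second moment count shows that $\Lambda$ typically contains four distinct elements $n,n+u,n+v,n+u+v$. They give $K_6(\Lambda)^6\ge(5/2)^2$, whereas $\gamma_6^6=6$. Our $p_0$ is effective but large, and we have not optimized it. We do not decide whether Theorem \ref{thm-int}(i) holds for non-even $p$ between $4$ and $p_0$. In that range (\ref{eq-two}) gives it with $8^{1/p}\gamma_p$ in place of $\gamma_p$.

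The difficulty is that for non-even $p$ the $L^p$ norm is affected by additive relations of every length; compare Neuwirth \cite{neu}. Aistleitner, Berkes and Tichy \cite{abt} obtain Gaussian behavior in every ordering of a sequence by controlling relations of all lengths, and their sequences grow faster than any polynomial. At polynomial density, relations of bounded length cannot be avoided.

We treat the small and the large coefficients separately. For the small ones we count only relations with four terms. This count shows that a frequency which correlates with the earlier ones can be recognized from a small sample of them, and a random set has few elements that can be recognized so cheaply. Among the large coefficients the relations do matter. We show that they contribute less than the deficit in Khintchine's inequality.

In Section \ref{sec-moment} we reduce the $p$-th moment to a question about finite systems of characters. In Section \ref{sec-proof} we answer that question and prove both theorems. The central limit theorem needed for the reduction is proved in Section \ref{sec-clt}.

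\section{Estimate of the $p$-th moment}\label{sec-moment}

\begin{defin}
Let $H\ge2$ be an integer. A random vector $(z_1,\dots,z_m)$ of unimodular complex numbers is \emph{$H$-sparse} if there is a subgroup $\RR\subset\Z^m$ such that $\E z_1^{k_1}\cdots z_m^{k_m}=\one_{k\in\RR}$ for all $k\in\Z^m$, and
\begin{equation}\label{eq-rank}
\operatorname{rank}(\RR\cap\Z^S)\le|S|/H\qquad\text{for all }S\subset\{1,\dots,m\}.
\end{equation}
Let $\K_H$ be the class of limits in law of sums $\sum a_jz_j$, where $z$ is $H$-sparse and $\sum|a_j|^2\le1$.
\end{defin}

The case $\RR=0$ is that of independent Steinhaus variables, so $G\in\K_H$. Concatenating independent $H$-sparse vectors gives an $H$-sparse vector. Hence $\sum c_iY_i\in\K_H$ for finitely many independent $Y_i\in\K_H$ and $\sum|c_i|^2\le1$.

Fix $p>4$ and put
\[\rho=s/N,\qquad\beta_N=s^{p/2}/N,\qquad\eta=(1-4/p)/20.\]
The following is the main result of this section. The word ``typical'' is defined in Section \ref{sec-set}.

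\begin{thm}\label{thm-red}
Let $(\Lambda_N)$ be typical, and let $F_N$ have frequencies in $\Lambda_N$ and $\|F_N\|_2=1$.
\begin{itemize}
\item[(i)] We have $\E|F_N|^p\le O(1)+(1+o(1))\beta_N$.
\item[(ii)] Suppose $\beta_N\to\beta<\infty$ and $s=O(N^{1/H})$. Then along a subsequence $F_N$ converges in law to some $Y\in\K_H$, and
\[\limsup\E|F_N|^p\le\E|Y|^p+\beta.\]
\end{itemize}
\end{thm}

\subsection{Typical sets}\label{sec-set}

For functions on $\Z_N$ we write $\langle u,v\rangle=\E u\bar v$ and $\wh u(n)=\langle u,e_n\rangle$. Constants $C$ may depend on $p$ unless we say otherwise.

\begin{lemma}\label{lem-count}
For each $m\ge1$, let $\mathcal S_m$ be a deterministic family of at most $N^{5m}$ subsets of $\Z_N$. With probability tending to one,
\[|\Lambda\cap S|\le\eta^{-1}\big(6m+N^\eta\rho|S|\big)\qquad\text{for all $m$ and all }S\in\mathcal S_m.\]
\end{lemma}

\begin{proof}
We have $\E N^{\eta|\Lambda\cap S|}\le\exp(N^\eta\rho|S|)\le N^{N^\eta\rho|S|}$. By Markov's inequality, a given $S$ fails with probability at most $N^{-6m}$. Now sum over $S$ and $m$.
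\end{proof}

Each of the following properties also has probability tending to one.
\begin{itemize}
\item[(T1)] $\big||\Lambda|-s\big|\le s^{2/3}$. If $s\ge N^{1/p}$, then also $|\sum_{n\in\Lambda}e_n(x)|\le C\sqrt{s\log N}$ for all $x\ne0$.
\item[(T2)] If $\beta_N$ is bounded, every element of $\Z_N$ has at most $r=r(p)$ representations $\pm n\pm n'$ with distinct $n,n'\in\Lambda$.
\item[(T3)] If $s=O(N^{1/H})$ and $m,L$ are fixed, no $m$ distinct elements of $\Lambda$ satisfy more than $m/H$ linearly independent homogeneous relations with integer coefficients in $[-L,L]$.
\end{itemize}
Property (T1) follows from the inequalities of Chebyshev and Bernstein.

For (T2), fix the element and the signs. The probability of $t$ disjoint representations is at most $(N\rho^2)^t=O(N^{-(1-4/p)t})$, which is $O(N^{-2})$ for a suitable $t=t(p)$. Each $n$ occurs in at most two representations, so a union bound gives (T2).

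For (T3), note that $t$ independent relations stay independent modulo a large prime $N$. The expected number of solutions in $\Lambda$ is then at most $N^{m-t}\rho^m=O(N^{m/H-t})$. In particular (T3) gives $0\notin\Lambda$.

We shall apply Lemma \ref{lem-count} twice, in Lemma \ref{lem-dual} and in Section \ref{sec-clt}, to families which depend only on $N$ and $p$. A sequence of sets $\Lambda_N$, indexed by infinitely many primes, is \emph{typical} if these two conclusions and each instance of (T1)--(T3) hold for all large $N$. There are countably many conditions. By the Borel--Cantelli lemma, every sequence of primes has a subsequence along which the random sets are almost surely typical.

\subsection{Study of the large values}

The next estimate is essentially due to Talagrand \cite{tal}. We give a short proof. It combines an energy decrement, as in weak regularity lemmas \cite{fk}, with a count of level sets like that used for restricted isometries \cite{hr}.

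Put $q=p+1$ and $q'=q/(q-1)$. We use the smoothness inequality for $L^q$, valid for every exponent $q\ge2$ (see \cite{bcl}):
\begin{equation}\label{eq-smooth}
\tfrac12\|u+w\|_q^2\le\tfrac12\|u\|_q^2+\re\langle w,Du\rangle+\tfrac{q-1}2\|w\|_q^2.
\end{equation}
Here $Du=\|u\|_q^{2-q}|u|^{q-2}u$ and $D0=0$.

\begin{lemma}\label{lem-dual}
For typical $\Lambda$ and every function $h$ on $\Z_N$,
\[\sum_{n\in\Lambda}|\wh h(n)|^2\le C\big(\|h\|_{q'}^2+N^\eta\rho\|h\|_2^2\big).\]
\end{lemma}

\begin{proof}
Assume $\|h\|_{q'}=1$, so that $|\wh h|\le1$. The functional $\Phi(u)=\frac12\|u\|_q^2-\re\langle u,h\rangle$ is at least $-\frac12$. Start from $u=0$ and run through stages $j=0,1,\dots,\lfloor\log_2N\rfloor$.

In stage $j$, as long as some $n\in\Z_N$ has $|\wh h(n)-\wh{Du}(n)|>2^{-j}$, add $\zeta2^{-j}e_n/(2q)$ to $u$. Here $\zeta\in\{\pm1,\pm i\}$ is chosen so that $\re\langle\zeta e_n,h-Du\rangle\ge2^{-j-1}$. By (\ref{eq-smooth}), each step lowers $\Phi$ by at least $4^{-j}/(8q)$. So every stage ends, and the number $m_j$ of steps in stages $0,\dots,j$ satisfies $\sum_j4^{-j}m_j\le C$.

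Let $u_j$ be the function at the end of stage $j$, and let $S_j=\{n:|\wh{Du_j}(n)|>2\cdot2^{-j}\}$. Then
\[\{|\wh h|>3\cdot2^{-j}\}\subset S_j\subset\{|\wh h|>2^{-j}\}.\]
The set $S_j$ is determined by $j$ and by $m_j$ steps, each with at most $N^2$ possibilities. Thus Lemma \ref{lem-count} applies to it with $m=m_j+1$. Coefficients of modulus at most $6/N$ contribute $O(1/N)$ to our sum. The others contribute at most
\[36\sum_j4^{-j}|\Lambda\cap S_j|\le C\sum_j4^{-j}\big(m_j+1+N^\eta\rho|S_j|\big)\le C+CN^\eta\rho\|h\|_2^2.\qedhere\]
\end{proof}

\begin{lemma}\label{lem-tail}
Let $\Lambda$ be typical. Uniformly in $M\ge1$ and in $F$ with frequencies in $\Lambda$ and $\|F\|_2=1$,
\[\E|F|^p\one_{|F|>M}\le C/M+(1+o(1))\beta_N+o(1).\]
\end{lemma}

\begin{proof}
Let $\mu$ be the measure of $\{|F|>\lambda\}$, and take $h=(F/|F|)\one_{|F|>\lambda}$. Lemma \ref{lem-dual} gives
\[\lambda\mu\le\langle F,h\rangle\le C\big(\mu^{1/q'}+(N^\eta\rho\mu)^{1/2}\big).\]
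Hence $\mu\le C(\lambda^{-p-1}+N^\eta\rho\lambda^{-2})$. Summing over dyadic $\lambda$, we get
\begin{equation}\label{eq-mid}
\E|F|^p\one_{M<|F|\le U}\le C/M+CN^\eta\rho\,U^{p-2}.
\end{equation}
If $s<N^{1/p}$, take $U=|\Lambda|^{1/2}\ge\|F\|_\infty$. The last term is $O(N^{\eta-1/2})$, and we are done.

Otherwise take $U=s^{1/3}$. The last term is then $C\beta_NN^\eta s^{-(p-2)/6}=o(\beta_N)$. For the values above $U$ we use the Hal\'asz--Montgomery argument. Let $X=\{x:|F(x)|>U\}$ and $V=\sum_{x\in X}|F(x)|^2$. Then $V$ is at most the norm of the matrix $\big(\sum_{n\in\Lambda}e_n(x-y)\big)_{x,y\in X}$. By (T1),
\[V\le|\Lambda|+C|X|\sqrt{s\log N}\le|\Lambda|+CVs^{-1/6}\sqrt{\log N}.\]
So $V\le(1+o(1))s$, and $X$ contributes at most $V^{p/2}/N\le(1+o(1))\beta_N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-red}}

Part (i) is Lemma \ref{lem-tail} with $M=1$. For part (ii) we need the following result, whose proof occupies Section \ref{sec-clt}.

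\begin{prop}\label{prop-clt}
Let $(\Lambda_N)$ be typical, with $\beta_N$ bounded. Let $W_N=\sum_{n\in\Lambda_N}a_ne_n$, where the coefficients depend on $N$, $\|W_N\|_2$ is bounded and $\max|a_n|\to0$. Then for any $k=k(N)\in\Z_N$,
\[\E\big[e_k\exp(i\re W_N)\big]=\one_{k=0}\exp(-\|W_N\|_2^2/4)+o(1).\]
\end{prop}

Write $F_N=\sum_ja_{j,N}e_{n_j}$ with $|a_{1,N}|\ge|a_{2,N}|\ge\cdots$. By tightness and a diagonal argument, we can pass to a subsequence such that
\begin{itemize}
\item $F_N$ converges in law to some $Y$;
\item $a_{j,N}\to a_j$ for each $j$;
\item for each finitely supported integer vector $k$, the relation $\sum k_jn_j=0$ holds either for all large $N$ or for no large $N$.
\end{itemize}
For fixed $m$, the relations that eventually hold among $n_1,\dots,n_m$ form a subgroup of $\Z^m$. It satisfies (\ref{eq-rank}) by (T3). Therefore $(e_{n_1},\dots,e_{n_m})$ converges in law to an $H$-sparse vector $z$.

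Choose $m_N\to\infty$ so slowly that $\sum_{j\le m_N}|a_{j,N}-a_j|^2\to0$, and let $W_N=\sum_{j>m_N}a_{j,N}e_{n_j}$. The coefficients of $W_N$ are at most $m_N^{-1/2}$, and $\|W_N\|_2^2\to\sigma^2:=1-\sum|a_j|^2$. Apply Proposition \ref{prop-clt} to the complex multiples of $W_N$, with the frequency $\sum_{j\le m}k_jn_j$. It shows that $(e_{n_1},\dots,e_{n_m},W_N)$ converges in law to $(z,\sigma G)$, with $G$ independent of $z$.

The squared $L^2$ norm of the part of $F_N$ with $m<j\le m_N$ tends to $\sum_{j>m}|a_j|^2$. Hence $Y$ is the limit in law of $\sum_{j\le m}a_jz_j+\sigma G$ as $m\to\infty$, and $Y\in\K_H$. Finally, Lemma \ref{lem-tail} gives
\[\limsup\E|F_N|^p\le\E\min(|Y|,M)^p+C/M+\beta.\]
Letting $M\to\infty$ completes the proof. \quad$\square$

\section{Proofs of Theorems \ref{thm-int} and \ref{thm-ran}}\label{sec-proof}

\subsection{Some lemmas}

Let $g$ be a real standard Gaussian variable, and write $y_+=\max(y,0)$. For any complex random variable $W$ and an independent uniform angle $\theta$,
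\begin{equation}\label{eq-real}
\frac{\E|W|^p}{\gamma_p^p}=\frac{\E(\sqrt2\re e^{i\theta}W)_+^p}{\E g_+^p}.
\end{equation}
We use the Bessel functions defined by $e^{x\cos\theta}=\sum_{k\in\Z}I_k(x)e^{ik\theta}$. Recall that
\begin{equation}\label{eq-prod}
I_0(x)=\prod_{\nu\ge1}(1+x^2/j_\nu^2),\qquad j_\nu>0,\qquad\sum_\nu j_\nu^{-2}=\tfrac14.
\end{equation}

The best upper constant in Khintchine's inequality for Steinhaus variables is $\gamma_p$ \cite{bac,kk}. We need a version with a deficit, which follows from standard comparison arguments.

\begin{lemma}\label{lem-st}
Let $Z_j$ be independent Steinhaus variables, let $\sum|a_j|^2=1$ and $\delta=\max|a_j|$. For $p\ge4$,
\[\E\Big|\sum a_jZ_j\Big|^p\le(1-\delta^4/2)\gamma_p^p.\]
\end{lemma}

\begin{proof}
Let $\xi=\sqrt2\cos\theta$ and $\kappa(y)=\E(g-y)_+^3-\E(\xi-y)_+^3$. The first three moments of $g$ and $\xi$ agree, so $\kappa,\kappa',\kappa'',\kappa'''$ vanish at $\pm\infty$. If $\kappa$ changed sign, then $\kappa^{(4)}$ would change sign at least five times. But $\kappa^{(4)}/6$ is the difference of the two densities. It changes sign exactly four times, because on $(0,\sqrt2)$ one density decreases and the other increases. As $\kappa(y)>0$ for large $y$, we get $\kappa\ge0$.

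The function $x_+^p$ is a positive mixture of the functions $(x-y)_+^3$. So in (\ref{eq-real}) we may replace all terms but the largest by Gaussians, one at a time, without decreasing the moment. This gives
\[\E\Big|\sum a_jZ_j\Big|^p\le\E T^{p/2},\qquad T=|\delta+\sigma G|^2,\quad\sigma^2=1-\delta^2.\]
By continuity we may assume $\sigma>0$. The density of $T$ is $\sigma^{-2}e^{-(t+\delta^2)/\sigma^2}I_0(2\delta\sqrt t/\sigma^2)$, which is log-concave by (\ref{eq-prod}). By a theorem of Borell \cite{bor}, for any log-concave density on $(0,\infty)$ the function $R(u)=\E T^u/\Gamma(1+u)$ is log-concave. Here $R(0)=R(1)=1$ and $R(2)=1-\delta^4/2$. Hence $R(p/2)\le R(2)$.
\end{proof}

\begin{lemma}\label{lem-bes}
Let $x$ be complex and $b=\re x$. Then $|I_k(x)|\le e^{b^2/4}$ for all $k$. Moreover,
\begin{align}
\Big(\sum_k|I_k(x)|^t\Big)^{1/t}&\le\exp\Big(\frac t{t-1}\cdot\frac{b^2}4\Big)&&(t\ge2),\label{eq-hy}\\
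|I_k(x)|&\le\min(0.99,|x|)\,e^{b^2/4}&&(k\ne0).\label{eq-gap}
\end{align}
\end{lemma}

\begin{proof}
The integral formula for $I_k$ and (\ref{eq-prod}) give $|I_k(x)|\le I_0(b)\le e^{b^2/4}$. By the Hausdorff--Young inequality, the left side of (\ref{eq-hy}) is at most $I_0(t'b)^{1/t'}$, where $t'=t/(t-1)$. This proves (\ref{eq-hy}). The recurrence $2kI_k=x(I_{k-1}-I_{k+1})$ gives the factor $|x|$ in (\ref{eq-gap}).

For $|b|\le1$, use $I_k=I_{-k}$ and (\ref{eq-hy}) with $t=2$. We get $|I_k(x)|\le2^{-1/2}e^{b^2/2}\le0.91e^{b^2/4}$. For $|b|\ge1$, the product (\ref{eq-prod}) shows that $I_0(b)e^{-b^2/4}\le I_0(1)e^{-1/4}<0.99$.
\end{proof}

\begin{lemma}\label{lem-sparse}
Let $Y\in\K_H$.
\begin{itemize}
\item[(i)] For $p\ge4$ we have $\|Y\|_p\le\gamma_p\sqrt{H/(H-1)}$. Also $\E Y=0$.
\item[(ii)] There is an absolute integer $H_0\ge8$ such that $\|Y\|_p\le\gamma_p$ whenever $H\ge H_0$ and $5\le p\le3H$.
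\end{itemize}
\end{lemma}

\begin{proof}
By Fatou's lemma and homogeneity, it suffices to prove the inequalities for $Y=\sum_{j\le m}a_jz_j$ with $\sum|a_j|^2=1$.

We first partition the indices. Edmonds' packing theorem \cite{edm} says that a matroid on a set $E$, with rank function $\operatorname{rk}$, has $H$ disjoint bases if
\[|S|\ge H\big(\operatorname{rk}E-\operatorname{rk}(E\setminus S)\big)\qquad\text{for all }S\subset E.\]
Apply it to the $m$ coordinate functionals on $\RR\otimes\Q$. The difference of ranks equals $\operatorname{rank}(\RR\cap\Z^S)$, so the hypothesis is (\ref{eq-rank}). After distributing the unused indices, we obtain a partition $R_1,\dots,R_H$ of $\{1,\dots,m\}$ such that
\begin{equation}\label{eq-inj}
k\mapsto k|_{R_i}\ \text{ is injective on $\RR$, for each $i$.}
\end{equation}

(i) By (\ref{eq-inj}), the $z_j$ with $j\notin R_i$ are independent Steinhaus variables. Since $Y=(H-1)^{-1}\sum_i\sum_{j\notin R_i}a_jz_j$, Lemma \ref{lem-st} and the Cauchy--Schwarz inequality give the bound. These sums have mean zero and bounded fourth moments, so their limits also have mean zero.

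(ii) All constants in this part are absolute. Let $\delta=\max|a_j|$ and $X=\sqrt2\re Y$. Let $X_0$ be the same sum formed with independent Steinhaus variables. Take $u$ with $\re u=\sqrt p$, and put $x_j=\sqrt2u|a_j|$ and $b_j=\re x_j$. Then $\sum b_j^2/4=p/2$.

For $l\in\Z^{R_i}$, let $w_i(l)=\prod_{j\in R_i}|I_{l_j}(x_j)|$. Expand $e^{uX}$ in its absolutely convergent Fourier series. The term $k=0$ gives $\E e^{uX_0}$. By H\"older's inequality and (\ref{eq-inj}),
\begin{align*}
|\E e^{uX}-\E e^{uX_0}|&\le\sum_{k\in\RR\setminus\{0\}}\prod_{i=1}^Hw_i(k|_{R_i})\le\prod_{i=1}^H\Big(\sum_{l\ne0}w_i(l)^H\Big)^{1/H}\\
&\le\prod_{i=1}^H\Big(\sup_{l\ne0}w_i(l)\Big)^{1/2}\|w_i\|_{\ell^{H/2}}^{1/2}.
\end{align*}
Put $\omega=\min(0.99,\sqrt2|u|\delta)$ and $B_i=\sum_{j\in R_i}b_j^2/4$. By Lemma \ref{lem-bes}, the supremum is at most $\omega e^{B_i}$ and the norm is at most $e^{B_iH/(H-2)}$. As $p\le3H$ and $H\ge8$, we obtain
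\[|\E e^{uX}-\E e^{uX_0}|\le\omega^{H/2}\exp\Big(\frac p2+\frac p{2(H-2)}\Big)\le C\,(0.99)^{H/2}\,\delta^4|u|^4e^{p/2}.\]
Now use the inversion formula
\[y_+^p=\frac{\Gamma(p+1)}{2\pi i}\int_{\re u=\sqrt p}e^{uy}u^{-p-1}\,du.\]
For $p\ge5$, the integral of $|u|^{3-p}$ over this line is at most $\pi p^{2-p/2}$. Stirling's formula gives $\Gamma(p+1)e^{p/2}p^{-p/2}\le C\sqrt p\,\E g_+^p$. Therefore
\[|\E X_+^p-\E(X_0)_+^p|\le C(3H)^{5/2}(0.99)^{H/2}\,\delta^4\,\E g_+^p.\]
Choose $H_0$ so that the right side is at most $\frac12\delta^4\E g_+^p$ for all $H\ge H_0$.

By Lemma \ref{lem-st} and (\ref{eq-real}), we have $\E(X_0)_+^p\le(1-\delta^4/2)\E g_+^p$. Hence $\E X_+^p\le\E g_+^p$. The same holds for every rotation $e^{i\theta}Y$, and (\ref{eq-real}) finishes the proof.
\end{proof}

We set $p_0=2H_0$.

\subsection{Proof of Theorem \ref{thm-ran}}

By the subsequence criterion for convergence in probability, it suffices to treat a typical sequence with $\beta_N\to\beta\in[0,\infty]$. Let $F^\circ=|\Lambda|^{-1/2}\sum_{n\in\Lambda}e_n$. Then $|F^\circ(0)|^p/N=(1+o(1))\beta_N$. If $\beta=\infty$, this and Theorem \ref{thm-red}(i) prove all the assertions.

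Suppose $\beta<\infty$. By Proposition \ref{prop-clt}, $F^\circ$ converges in law to $G$. For fixed $M$,
\[\E|F^\circ|^p\ge\E\min(|F^\circ|,M)^p+(|\Lambda|^{p/2}-M^p)/N.\]
Letting $N\to\infty$ and then $M\to\infty$ gives $\liminf K_p(\Lambda)^p\ge\gamma_p^p+\beta$.

For the upper bounds, apply Theorem \ref{thm-red}(ii) to extremal polynomials, with $H=\lfloor p/2\rfloor$. Since
\[(H/(H-1))^{p/2}\le(H/(H-1))^{H+1}\le8,\]
Lemma \ref{lem-sparse}(i) gives (\ref{eq-two}). If $p\ge p_0$, then $H\ge H_0$ and $p\le3H$, so Lemma \ref{lem-sparse}(ii) gives (\ref{eq-main}). If $5\le p<p_0$ and $s\le N^{2/p_0}$, take $H=H_0$ instead. \quad$\square$

\subsection{Proof of Theorem \ref{thm-int}}\label{sec-int}

Let $p\ge p_0$ and $H=\lfloor p/2\rfloor$. Fix a small $\beta>0$ and take $s=(\beta N)^{2/p}$.

\emph{Part (i).} Regard $\Lambda$ as a subset of $\{1,\dots,N\}$. A uniform point of $\mathbb R/\Z$ can be written as $(x+t)/N$, with $x$ uniform in $\{0,\dots,N-1\}$ and $t$ uniform in $[0,1)$. Fixing $t$ only changes the phases of the coefficients. So the constant of $\Lambda$ on the circle is at most its constant on $\Z_N$, which tends to $(\gamma_p^p+\beta)^{1/p}$. This proves (i) for large primes. Bertrand's postulate gives all large $N$. Singletons cover the remaining $N$ once $c$ is decreased.

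\emph{Part (ii).} Fix a typical sequence $(\Lambda_N)$. We claim that for large $N$, every $F$ with frequencies in $\Lambda_N$ and $\|F\|_2=1$ can be coupled with some $Y\in\K_H$ so that $\E|F-Y|^p\le2\beta$.

If not, apply Theorem \ref{thm-red}(ii) to a sequence of counterexamples. By Skorokhod's theorem we may assume $F_N\to Y$ almost surely. The Brezis--Lieb lemma \cite{bl} gives
\[\E|F_N-Y|^p=\E|F_N|^p-\E|Y|^p+o(1)\le\beta+o(1),\]
a contradiction.

Take large $N_1<N_2<\cdots$ from our sequence. On $\Z_{N_1}\times\dots\times\Z_{N_k}$, consider $\sum c_iF_i(x_i)$, where $\sum|c_i|^2=1$ and $F_i$ is as above for $N_i$. Choose independent couplings $(F_i,Y_i)$. Then $\sum c_iY_i\in\K_H$, and the variables $F_i-Y_i$ are independent with mean zero. By Lemma \ref{lem-sparse}(ii) and repeated use of (\ref{eq-smooth}) with exponent $p$,
\begin{equation}\label{eq-sum}
\Big\|\sum c_iF_i\Big\|_p\le\gamma_p+\sqrt{p-1}\,(2\beta)^{1/p}.
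\end{equation}
As in part (i), the same bound holds on $(\mathbb R/\Z)^k$.

Next choose integers $M_1<M_2<\cdots$ so that the sets $M_i\Lambda_{N_i}$ are disjoint and
\[\|P(M_1x,\dots,M_kx)\|_p\le\prod_{i\le k}(1+2^{-i}\beta)\,\|P\|_p\]
for every trigonometric polynomial $P$ of degree at most $N_i$ in its $i$-th variable. This is possible by induction on $k$. Indeed, on any finite-dimensional space of trigonometric polynomials $P'(x,y)$, the ratio $\|P'(x,Mx)\|_p/\|P'\|_p$ tends to $1$ uniformly as $M\to\infty$. One then applies the inductive hypothesis for each fixed $y$.

Let $A=\bigcup_iM_i\Lambda_{N_i}$. By (\ref{eq-sum}), $K_p(A)\le\gamma_p+\varepsilon$ if $\beta$ is small. On the other hand, $|\sum_{n\in\Lambda_N}e^{2\pi inx}|\ge|\Lambda_N|/2$ for $|x|\le1/(6N)$. So $K_q(A)\ge c'N_i^{1/p-1/q}$ for all $i$, with some $c'>0$. Thus $A$ is not $\Lambda(q)$ for any $q>p$.

\emph{Lower bounds.} Fix $m$. From any sets $A$ with $|A|\to\infty$ we can greedily choose $b_1,\dots,b_m$ satisfying no nontrivial relation with coefficients in $[-L,L]$, where $L\to\infty$. The corresponding characters converge in law to independent Steinhaus variables. Taking equal coefficients and letting $m\to\infty$ proves that $K_p(A)\ge\gamma_p-o(1)$.

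Now let $2<p<4$. Suppose that, along a sequence of sets $A$, the number of $b$ with $b,b+h\in A$ tends to infinity for some $h=h(A)\ne0$. Choose such $b_1,\dots,b_m$ greedily, now avoiding small relations among $h,b_1,\dots,b_m$. The polynomials $(1+e^{2\pi ihx})\sum_je^{2\pi ib_jx}$ show that
\[\liminf K_p(A)\ge\gamma_p\|1+Z_1\|_p/\sqrt2>\gamma_p.\]
So for small $\varepsilon$ there is $r_0$ such that, if $K_p(A)\le\gamma_p+\varepsilon$, every nonzero difference occurs at most $r_0$ times in $A$. Such a set has only $O(\sqrt N)$ elements in $[1,N]$. It is also $\Lambda(4)$, since the Cauchy--Schwarz inequality gives $\|F\|_4^4\le(r_0+1)\|F\|_2^4$. Thus (i) and (ii) both fail. \quad$\square$

\section{The analysis of the small coefficients}\label{sec-clt}

It remains to prove Proposition \ref{prop-clt}. We work with the product $\prod(1+if_j)$ of Salem and Zygmund \cite{sz}. The sampling step is a form of Maurey's empirical method \cite{pis}. Describing a set of candidates by a short list of elements is an idea familiar from the work of Kleitman and Winston \cite{kw}.

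\subsection{Deleting frequencies}

Let $\|W_N\|_2\le T$. Round the real and imaginary parts of the coefficients toward zero, to multiples of $1/N$. This changes $W_N$ by $O(s/N)=o(1)$ uniformly. Write $W_N=\sum_ja_je_{n_j}$ with $|a_1|\ge|a_2|\ge\cdots$, so that $|a_j|\le Tj^{-1/2}$. Fix an integer $Q\ge2$, and then a power of two $J_0$ which is large in terms of $p,Q,T$.

We examine the indices in order, starting with $P_0=e_k$. The index $j$ is \emph{deleted} if $j\le J_0$ or if
\[\max_\pm|\wh{P_{j-1}}(\pm n_j)|>j^{-1/2-\eta}.\]
Put $a_j^*=0$ if $j$ is deleted, and $a_j^*=a_j$ otherwise. Then set
\[f_j=\re(a_j^*e_{n_j}),\qquad P_j=P_{j-1}(1+if_j).\]
By construction, the final product $P$ satisfies
\begin{equation}\label{eq-mean}
|\E P-\one_{k=0}|\le\sum_j|\E f_jP_{j-1}|\le T\sum_{j>J_0}j^{-1-\eta}\le CTJ_0^{-\eta}.
\end{equation}

\begin{lemma}\label{lem-del}
For large $N$ and every power of two $J$ with $J_0\le J<|\Lambda|$, at most $CJ/Q$ indices in $(J,2J]$ are deleted. The constant $C$ depends only on $p$.
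\end{lemma}

\subsection{Proof of Lemma \ref{lem-del}}

All indices below are at most $\min(2J,|\Lambda|)$, and $C'$ denotes constants depending on $p,Q,T$. The set $\Lambda$ and the functions $f_l$ are now fixed.

\subsubsection{Sampling} Put $\xi_l=1$ for $l\le J/Q$. For $l>J/Q$, let the $\xi_l$ be independent, equal to $Q$ with probability $1/Q$ and to $0$ otherwise. Define
\[V_j=e_k\prod_{l\le j}(1+i\xi_lf_l).\]
Then $\E_\xi V_j=P_j$, and always $\|V_j\|_\infty\le e^{Q^2T^2/2}$.

Fix $j$, a frequency $\nu$, and $l$ with $J/Q<l<j$. The coefficient $\wh{V_{j-1}}(\nu)$ has the form $A_l+\xi_lB_l$, where $A_l$ and $B_l$ do not depend on $\xi_l$. Its variance in $\xi_l$ is $(Q-1)|B_l|^2$. The event $\xi_l=0$ has probability $1-1/Q$, and on it $B_l=i\,\wh{f_lV_{j-1}}(\nu)$. The Efron--Stein inequality bounds the variance by the sum of the expected coordinatewise variances. It therefore gives
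\[\E_\xi|\wh{V_{j-1}}(\nu)-\wh{P_{j-1}}(\nu)|^2\le Q\sum_{J/Q<l<j}\E_\xi|\wh{f_lV_{j-1}}(\nu)|^2.\]
In this sum $|a_l|^2\le QT^2/J$. Hence the total error
\[\Delta:=\sum_{J<j\le2J}\sum_\pm|\wh{V_{j-1}}(\pm n_j)-\wh{P_{j-1}}(\pm n_j)|^2\]
satisfies
\begin{equation}\label{eq-var}
\E_\xi\Delta\le\frac{C'}J\,\E_\xi\sum_{J<j\le2J}\ \sum_{l<j}\ \sum_{\pm,\pm}|\wh{V_{j-1}}(\pm n_j\pm n_l)|^2.
\end{equation}

\subsubsection{Relations with four terms} Divide $(J,2J]$ into $O(J^{2/3})$ blocks of length at most $J^{1/3}$. For $j$ in a block $(b,b']$, write $V_{j-1}=V_b+(V_{j-1}-V_b)$.

By (T2) and Parseval's identity, $V_b$ contributes at most $2r\|V_b\|_2^2\le C'$ to the triple sum in (\ref{eq-var}), for the whole block. Each factor in the block differs from $1$ by at most $QTJ^{-1/2}$, so $\|V_{j-1}-V_b\|_\infty\le C'J^{-1/6}$. By (T2) and Parseval again, this difference contributes at most $C'J^{-1/3}$ for each $j$. The triple sum is thus at most $C'J^{2/3}$, and $\E_\xi\Delta\le C'J^{-1/3}$.

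The expected number of nonzero $\xi_l$ is at most $3J/Q$. By Markov's inequality we can fix $\xi$ so that $\Delta\le C'J^{-1/3}$ and at most $9J/Q$ of the $\xi_l$ are nonzero.

\subsubsection{Counting} Put $\tau=\frac12(2J)^{-1/2-\eta}$ and
\[S=\big\{n\in\Z_N:\ \max_\pm|\wh{V_j}(\pm n)|>\tau\text{ for some }0\le j\le2J\big\}.\]
By Parseval's identity, $|S|\le C'J^{2+2\eta}$. A deleted index $j\in(J,2J]$ either has $n_j\in S$ or contributes at least $\tau^2$ to $\Delta$. The second case occurs at most $C'J^{2/3+2\eta}$ times.

The set $S$ is determined by $k$, $J$ and the ordered list of the pairs $(n_l,\xi_la_l^*)$ with $\xi_l\ne0$. For large $N$, each second entry lies in $N^{-1}\Z[i]$ and has modulus at most $N^{1/4}$. So each pair has at most $N^4$ possible values. Let $\mathcal S_m$ consist of the sets defined in this way by arbitrary $k$, $J\le N$ and lists of fewer than $m$ such pairs. This family does not depend on $\Lambda$, and it has at most $N^{5m}$ members. Lemma \ref{lem-count} gives
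\[|\Lambda\cap S|\le\eta^{-1}\big(54J/Q+6+C'N^\eta\rho J^{2+2\eta}\big).\]
Since $J\le2s=O(N^{2/p})$, we have $N^\eta\rho J^{1+2\eta}=O(N^{4/p-1+2\eta})=o(1)$. Also $2/3+2\eta<1$. So for large $J_0$ and $N$, the two cases together account for at most $CJ/Q$ indices. \quad$\square$

\subsection{Conclusion of the proof of Proposition \ref{prop-clt}}

Let $W^*=\sum a_j^*e_{n_j}$. Since $J|a_J|^2\le2\sum_{J/2<j\le J}|a_j|^2$, Lemma \ref{lem-del} gives
\begin{equation}\label{eq-loss}
\|W_N-W^*\|_2^2\le J_0\max_j|a_j|^2+\frac CQ\sum_JJ|a_J|^2\le o(1)+\frac{CT^2}Q,
\end{equation}
where $J$ runs over powers of two.

For small real $y$ we have $e^{iy}=(1+iy)\exp(-y^2/2+O(|y|^3))$. As $\sum|f_j|^3\le T^2\max|a_j|\to0$, it follows that, uniformly on $\Z_N$,
\[e_k\exp(i\re W^*)=P\exp\Big(-\frac12\sum_jf_j^2+o(1)\Big).\]
Moreover
\[\sum_jf_j^2=\frac12\|W^*\|_2^2+\frac12\re\sum_j(a_j^*)^2e_{2n_j}.\]
The frequencies $2n_j$ are distinct, so the last sum has $L^2$ norm at most $T\max|a_j|=o(1)$. Since $\|P\|_\infty\le e^{T^2/2}$, we obtain
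\[\E\big[e_k\exp(i\re W^*)\big]=\exp(-\|W^*\|_2^2/4)\,\E P+o(1).\]
By (\ref{eq-mean}) and (\ref{eq-loss}), the error in Proposition \ref{prop-clt} is at most $O_{p,T}(Q^{-1/2}+J_0^{-\eta})+o(1)$. Let $N\to\infty$, then $J_0\to\infty$, and then $Q\to\infty$. This proves Proposition \ref{prop-clt}. \quad$\square$

\end{document}
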